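\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{Definition}{Definition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Theorem}{Theorem}
\newcommand{\enp}{\hfill$\blacksquare$\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gu}{\mathfrak u}
\newcommand{\gk}{\mathfrak k}
\newcommand{\gp}{\mathfrak p}
\newcommand{\gt}{\mathfrak t}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lm}{\lambda}
\newcommand{\Lm}{\Lambda}
\newcommand{\kp}{\kappa}
\newcommand{\ep}{\epsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dep}{\operatorname{depth}}

\begin{document}
\title{Quantum limits on compact symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A quantum limit of a compact Riemannian manifold $M$ is a measure on $S^*M$ that describes the concentration of a sequence of Laplace eigenfunctions. For a compact symmetric space of arbitrary rank we determine the closed convex hull of the set of quantum limits. It consists of the mixtures of an explicit family of measures, which we call beams. Consequently, every quantum limit has the same null sets as a mixture of uniform measures on lifted maximal flats. For rational metrics, and in particular on all irreducible spaces, every mixture of the latter kind is a quantum limit. This classifies the measure classes and the supports of quantum limits on these spaces.

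We also solve the observability problem for the Schr\"odinger equation on every compact symmetric space. A continuous function observes the equation, in any positive time, if and only if it vanishes identically on no maximal flat. The main tool is a Berezin calculus with vector-valued coherent states, which remains valid at any distance from the walls of the Weyl chamber.
\end{abstract}

\section{Introduction}
This paper addresses two questions about a compact symmetric space of arbitrary rank: where can Laplace eigenfunctions of high frequency concentrate, and from which regions can the Schr\"odinger equation be observed? Three lines of earlier work are involved.

The first is the study of quantum limits. These measures are invariant under the geodesic flow, and the problem is to decide which invariant measures occur. On spheres all of them do, as shown by Jakobson and Zelditch \cite{JZ}. Maci\`a \cite{Mac1} extended this to the compact symmetric spaces of rank one. Flat tori lie at the opposite extreme. By a theorem of Bourgain their quantum limits are absolutely continuous in position, and Jakobson \cite{Jak} analysed the densities. For product manifolds see \cite{HPT}. In higher rank, regular highest weight vectors are known to concentrate on maximal flats; see Marshall \cite{Mar}. A description of all quantum limits meets two obstacles. An eigenspace of the Laplacian contains many irreducible representations, which interfere. Moreover, their highest weights may recede from the different walls of the Weyl chamber at unrelated speeds, or not at all.

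The second is control theory. Lebeau \cite{Leb} proved that the Schr\"odinger equation is observable from an open set that meets every geodesic. In rank one this condition is essentially necessary \cite{Mac2}. On tori every nonempty open set suffices, by work of Jaffard \cite{Jaf}, Komornik \cite{Kom}, and Anantharaman and Maci\`a \cite{AM}. To our knowledge, neither the quantum limits nor the observing regions had been determined on an irreducible space of higher rank, such as the group $SU(3)$.

The third is the classical limit of representations of compact groups by coherent states, developed by Gilmore \cite{Gil} and Simon \cite{Sim}. Along a ray $k\lm$ of highest weights, the resulting Berezin calculus is treated by Landsman \cite{Lan}, and for vector bundles by Hawkins \cite{Haw}. We need a version that is not confined to a ray and that handles several representations at once.

With this calculus we show that the role played by geodesics in rank one passes to the maximal flats. For a compact Lie group these are the two-sided translates of a maximal torus. Every quantum limit is spread out along maximal flats, and observability holds exactly when each maximal flat is seen. The criteria for spheres and for tori are the two extreme cases. We determine quantum limits completely up to convex hull and, for rational metrics, up to equivalence of measures. We do not decide exactly which mixtures of beams come from single eigenfunctions; this involves Diophantine questions already on flat tori \cite{Jak}.

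Section 2 defines quantum limits and observability, and proves an inequality for exponential sums. It does not involve symmetric spaces. Section 3 collects known facts on highest weight functions. Section 4 develops the Berezin calculus. Section 5 contains our three theorems: the description of the convex hull, the classification of measure classes and supports, and the observability criterion.

\section{On quantum limits and observability}
Let $M$ be a compact connected Riemannian manifold, with volume measure normalized to mass one and Laplacian $\Delta\geq0$. We write $\sigma(A)\in C(S^*M)$ for the principal symbol of a classical pseudodifferential operator $A$ of order zero.

\begin{Definition}
A measure $\nu$ on $S^*M$ is a stationary limit if there are finite families $(u_{n,j})_j$ of eigenfunctions of $\Delta$, whose smallest eigenvalue tends to infinity with $n$, such that
\begin{equation}\label{ql}
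\lim_{n\to\infty}\sum_j\la Au_{n,j},u_{n,j}\ra=\int\sigma(A)\,d\nu
\end{equation}
for all $A$. It is a quantum limit if each family can be taken to be a single unit vector.
\end{Definition}

We use the following standard properties of microlocal defect measures \cite{Ger}. If $\sum_j\|u_{n,j}\|^2$ is bounded and the eigenvalues tend to infinity, then (\ref{ql}) holds along a subsequence for some positive measure $\nu$. If the limits of two sequences of eigenfunctions $u_n$ and $v_n$ have disjoint supports, then $\la Au_n,v_n\ra\to0$. By a diagonal argument, the set of quantum limits is weakly closed, and each element of its closed convex hull is a stationary limit.

\begin{Definition}
A function $b\in C(M)$ observes the Schr\"odinger equation in time $T>0$ if there is a constant $C$ such that
\[
\|u\|^2\leq C\int_0^T\|b\,e^{-it\Delta}u\|^2\,dt\qquad\text{for all }u\in L^2(M).
\]
\end{Definition}

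The next lemma is the observability inequality for flat tori \cite{Jaf,Kom}. We need it for an arbitrary lattice, so we include a proof, based on the methods of Kahane \cite{Kah} and Haraux \cite{Har}.

\begin{Lemma}\label{torus}
Let $\Gamma$ be a lattice in a Euclidean space $\ga$, and put $B_\ep=\{(H,t)\in\ga\times\R:|H|<\ep,\ |t|<\ep\}$. For each $\ep>0$ there is a $C$ such that
\[
\sum_{k\in\Gamma}|z_k|^2\leq C\int_{B_\ep}\Big|\sum_{k\in\Gamma}z_k\,e^{i(\la k,H\ra-t|k+c|^2)}\Big|^2\,dH\,dt
\]
for all $c\in\ga$ and all finitely supported $(z_k)$. The same holds for coefficients in a Hilbert space.
\end{Lemma}

The last assertion follows from the first by expansion in an orthonormal basis. We use induction on $r=\dim\ga$, the case $r=0$ being trivial. Let $e_k$ denote the exponential in the statement. Put $\hat h(p)=\int h(y)e^{ip\cdot y}dy$ on $\ga\times\R$, and $q_l(c')=(l,-|l|^2-2\la l,c'\ra)$. Then $e_{k+l}\bar e_k$ has frequency $q_l(k+c)$. Fix $\eta>0$ with $\eta\sum_{l\in\Gamma}(1+|l|)^{-r-1}\leq\frac12$.

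We claim that there are $R$ and $C_1$ with the following property. Whenever $|c'|\geq R$, some function $h$ supported in $B_{\ep/2}$ satisfies
\begin{equation}\label{peak}
\hat h(0)=1,\qquad|\hat h(p)|\leq C_1(1+|p|)^{-2r-4},\qquad|\hat h(q_l(c'))|\leq\eta(1+|l|)^{-r-1}\quad(l\neq0).
\end{equation}
If not, choose $c_n$ with $|c_n|\geq n$ for which this fails with $C_1=n$. Along a subsequence, each $|\la l,c_n\ra|$ is either bounded or tends to infinity. The $l$ of the first kind form a subgroup $\Gamma'$ of rank less than $r$. Apply the induction hypothesis in the span of $\Gamma'$, with $c$ the projection of $c_n$. By duality it provides measures in $B_{\ep/4}$, of bounded total variation, whose transforms equal $\delta_{l0}$ at $q_l(c_n)$ for $l\in\Gamma'$. Convolve them with a fixed smooth function of integral one supported in $B_{\ep/4}$. The first two conditions in (\ref{peak}) then hold with a constant independent of $n$. The third holds for large $n$, since $|q_l(c_n)|\geq|l|$ and $\min_{l\notin\Gamma'}|q_l(c_n)|\to\infty$. This contradiction proves the claim.

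Suppose first that $f=\sum z_ke_k$ involves only $k$ with $|k+c|\geq R$. For these $k$ let $h_k$ be the function belonging to $c'=k+c$, and put
\[
y_k=\int f\bar e_kh_k=\sum_lz_{k+l}\,\hat h_k(q_l(k+c)).
\]
By (\ref{peak}) and Young's inequality, $\|y-z\|_{\ell^2}\leq\frac12\|z\|_{\ell^2}$. By (\ref{peak}) and Plancherel's theorem, the Gram matrix of the functions $\bar e_kh_k$ has entries $O((1+|k-k'|)^{-r-1})$, so it is bounded on $\ell^2$. Hence $\|z\|_{\ell^2}\leq2\|y\|_{\ell^2}\leq C\|f\|_{L^2(B_{\ep/2})}$.

At most $N$ frequencies remain, with $N$ independent of $c$, and we add them one at a time. To add $k_0$, take a probability density $\chi$ on $\ga$ supported in $|H'|<\ep/2N$, and consider
\[
f(H,t)-\int\chi(H')e^{-i\la k_0,H'\ra}f(H+H',t)\,dH'.
\]
Here $z_k$ has been multiplied by $1-\hat\chi(k-k_0)$. This factor vanishes at $k_0$ and is bounded away from zero on the rest of $\Gamma$. The inequality already proved therefore bounds $\sum_{k\neq k_0}|z_k|^2$, at the cost of enlarging the range of $H$ by $\ep/2N$. The coefficient $z_{k_0}$ is then bounded by subtraction, because periodicity in $H$ gives $\|\sum z_ke_k\|_{L^2(B_\ep)}\leq C\|z\|_{\ell^2}$. \enp

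\section{Symmetric spaces and highest weight functions}
From now on $M$ is a compact connected Riemannian symmetric space; flat factors are allowed. Let $U$ be the identity component of its isometry group, $K$ the stabilizer of a point $o$, and $\gu=\gk\oplus\gp$ the Cartan decomposition. Fix an invariant inner product on $\gu$ for which $\gk\perp\gp$ and which induces the metric. Each $X\in\gu$ defines a Killing field $X_M$, and $\Delta=-\sum(Y_j)_M^2$ for an orthonormal basis $Y_j$ of $\gu$.

The momentum map $J:T^*M\to\gu$ is given by $\la J(x,\eta),X\ra=\eta(X_M(x))$, and satisfies $|J(x,\eta)|=|\eta|$. We use it to make the identification
\[
S^*M=\{(g\cdot o,\Ad(g)\xi):g\in U,\ \xi\in\gp,\ |\xi|=1\}\subset M\times\gu.
\]

Let $\ga\subset\gp$ be maximal abelian. Its dimension $r$ is the rank of $M$, and the tori $g\exp(\ga)\cdot o$ are the maximal flats. Extend $\ga$ to a Cartan subalgebra $\gt$ of $\gu$. A vector $v$ has weight $\mu\in\gt$ if $\exp(H)v=e^{-i\la\mu,H\ra}v$. Choose compatible positive systems for the roots of $\gt$ and the restricted roots of $\ga$. The closed Weyl chamber $\ga^+$ then lies in the closed Weyl chamber of $\gt$. We write $\Sigma_0$ for the set of simple restricted roots, $W$ for the Weyl group of $\ga$, and $\rho$ for half the sum of the positive restricted roots, counted with multiplicity.

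Let $\Lm\subset\ga$ be the lattice of characters of the torus $\exp(\ga)\cdot o$, and put $\Lm^+=\Lm\cap\ga^+$. The lattice is $W$-invariant and contains a positive integer multiple of $\rho$. It satisfies $\la\Lm,\alpha\ra\subset|\alpha|^2\Z$ for $\alpha\in\Sigma_0$. The group $U$ acts on functions by $(gf)(x)=f(g^{-1}x)$. The Cartan--Helgason theorem \cite{Hel,Tak} reads as follows.

\begin{Proposition}
One has $L^2(M)=\bigoplus_{\lm\in\Lm^+}V_\lm$, where $V_\lm$ is irreducible with highest weight $\lm$. The Laplacian acts on $V_\lm$ by $|\lm|^2+2\la\lm,\rho\ra$. A highest weight vector of $V_\lm$ does not vanish at $o$. The vectors in $V_\lm$ fixed by the identity component $K^0$ of $K$ form a line.
\end{Proposition}

Let $d_\lm=\dim V_\lm$, and let $f_\lm$ be the highest weight vector with $f_\lm(o)=1$. A product of highest weight functions is again one, so that
\begin{equation}\label{cartan}
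f_\lm f_\mu=f_{\lm+\mu}.
\end{equation}
The unit vectors $v_\lm=f_\lm/\|f_\lm\|$ obey Gilmore's formula (see \cite{Gil} and \cite[Lemma 3]{Lan})
\begin{equation}\label{gilmore}
\la gv_{\lm+\mu},v_{\lm+\mu}\ra=\la gv_\lm,v_\lm\ra\la gv_\mu,v_\mu\ra.
\end{equation}
We call a function on $M$ \emph{polynomial} if it lies in a finite sum of the spaces $V_\lm$. Polynomials are real analytic and form a dense subalgebra of $C(M)$. Multiplication by a polynomial $\psi$ has finite range: it maps $V_\mu$ into the sum of the $V_{\mu'}$ with $|\mu'-\mu|\leq C_\psi$. This is because the highest weights in $V_\mu\otimes V$ differ from $\mu$ by weights of $V$.

For $I\subset\Sigma_0$ let $\ga_I$ be the orthogonal complement of $I$ in $\ga$. Let $L_I$ be the centralizer of $\ga_I$ in $U$, which is connected. The orbit
\[
M_I=L_I\cdot o
\]
carries a unique $L_I$-invariant probability measure $m_I$. It contains the maximal flat $M_\emptyset=\exp(\ga)\cdot o$. For $\lm\in\Lm^+$ put
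\[
I(\lm)=\{\alpha\in\Sigma_0:\la\lm,\alpha\ra=0\},\qquad
\dep(\lm)=\min\big(\{|\lm|\}\cup\{\la\lm,\alpha\ra:\alpha\in\Sigma_0\setminus I(\lm)\}\big).
\]
Every $I$ is of the form $I(\lm)$. If $I(\lm)=I$, then $L_I$ is the centralizer of $\lm$, and it acts on $f_\lm$ by a character. In particular $|f_\lm|=1$ on $M_I$. Let $R_I$ be the set of positive roots of $\gt$ that do not vanish on $\ga_I$. Each $\beta\in R_I$ satisfies $\la\lm,\beta\ra\geq\dep(\lm)$, and the other positive roots are orthogonal to $\lm$.

Let $E^I_\kp\subset V_\kp$ be the span of the $L_I$-translates of $f_\kp$. It is the irreducible $L_I$-module of highest weight $\kp$, and it is the top $\ga_I$-weight space of $V_\kp$. The other $\ga_I$-weights are obtained from the top one by subtracting nonempty sums of elements of $R_I$. For a finite set $F\subset\Lm^+$ put
\[
E(I,F)=\bigoplus_{\kp\in F}E^I_\kp.
\]
The summands are inequivalent, and none of them vanishes at $o$. Hence restriction to $M_I$ is injective on $E(I,F)$, and we give this space the norm $\|\cdot\|_I$ of $L^2(m_I)$. If $I(\lm)=I$, then (\ref{cartan}) and the Weyl dimension formula give
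\begin{equation}\label{shift}
E^I_{\lm+\kp}=f_\lm E^I_\kp,\qquad
\frac{d_{\lm+\kp}}{d_\lm}=\dim E^I_\kp\prod_{\beta\in R_I}\frac{\la\lm+\kp+\delta,\beta\ra}{\la\lm+\delta,\beta\ra},
\end{equation}
where $\delta$ is half the sum of the positive roots of $\gt$. The product is at least 1, and tends to 1 as $\dep(\lm)\to\infty$.

\section{Berezin calculus along a face of the Weyl chamber}
In this section $I$ is fixed, $\lm$ ranges over the elements of $\Lm^+$ with $I(\lm)=I$, and limits refer to $\dep(\lm)\to\infty$. No relation is assumed between the sizes of the numbers $\la\lm,\alpha\ra$. We write $\xi_\lm=\lm/|\lm|$.

\begin{Lemma}\label{conc}
One has $|f_\lm|\leq1$, with equality exactly on $M_I$. The probability measures $|v_\lm(x)|^2dx$ converge weakly to $m_I$.
\end{Lemma}

The first assertion is trivial for $\lm=0$. In general, comparison of the eigenvalues of $f_\lm$ and $f_\lm^2=f_{2\lm}$ gives $\nabla f_\lm\cdot\nabla f_\lm=-|\lm|^2f_\lm^2$, where the product is complex bilinear. At a maximum $x$ of $|f_\lm|$ we have $df_\lm=if_\lm\eta$ with $\eta$ real, so $|\eta|=|\lm|$. Since $\lm_Mf_\lm=i|\lm|^2f_\lm$, we also have $\la J(x,\eta),\lm\ra=|\lm|^2$. It follows that $J(x,\eta)=\lm$. Write $x=g\cdot o$ and $\lm=\Ad(g)\xi$ with $\xi\in\ga^+$. An adjoint orbit meets the closed chamber of $\gt$ only once, so $\xi=\lm$ and $g\in L_I$. Thus $x\in M_I$, where $|f_\lm|=1$.

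For the second assertion put $c_\lm=\int_{K^0}\la kv_\lm,v_\lm\ra\,dk$. Evaluation at $o$ is the inner product with a $K^0$-fixed vector of norm $d_\lm^{1/2}$. Hence
\[
1=|f_\lm(o)|^2=d_\lm c_\lm\|f_\lm\|^2.
\]
We note that $0\leq\la kv_\mu,v_\mu\ra\leq1$ for all $k\in K^0$ and $\mu\in\Lm^+$. Indeed, the representation extends to the dual group, with Lie algebra $\gk+i\gp$. By the Bruhat decomposition of that group, a dense set of $k\in K^0$ has the form $\bar n\,m\,a\,n$. Here $n$ fixes $v_\mu$, and $a\in\exp(i\ga)$ multiplies it by a positive number. The element $m$ lies in the centralizer of $\ga$ in $K^0$; it preserves the line of $v_\mu$, and fixes $v_\mu$ because $v_\mu(o)\neq0$. Finally, $\bar n$ only adds vectors of lower weight. So $\la kv_\mu,v_\mu\ra>0$ for these $k$.

Now fix $\lm_0$ with $I(\lm_0)=I$. By (\ref{gilmore}) we have $c_{\lm+\lm_0}\leq c_\lm$. Together with (\ref{cartan}) and (\ref{shift}) this gives
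\[
\int_M|f_{\lm_0}|^2|v_\lm|^2\,dx=\frac{\|f_{\lm+\lm_0}\|^2}{\|f_\lm\|^2}\geq\frac{d_\lm}{d_{\lm+\lm_0}}\longrightarrow1.
\]
By the first assertion, every weak limit of $|v_\lm|^2dx$ is supported on $M_I$. It is $L_I$-invariant, so it equals $m_I$. \enp

A \emph{word} is a finite product of operators of two kinds: multiplication by a polynomial $\chi$, and $\hat X=-iX_M(1+\Delta)^{-1/2}$ with $X\in\gu$. To a word $A$ we attach the function $a(x,\xi)$ on $M\times\gu$ obtained by replacing these factors with $\chi(x)$ and $\la\xi,X\ra$. The restriction of $a$ to $S^*M$ is $\sigma(A)$. By the Stone--Weierstrass theorem these symbols span a dense subspace of $C(S^*M)$, so words suffice to identify the limit in (\ref{ql}).

Words have finite range, and the adjoint of a word is a word. The conjugates $A^g=g^{-1}Ag$ of a word $A$ are linear combinations of finitely many fixed words, with coefficients continuous in $g$. The function attached to $A^g$ is $a(gx,\Ad(g)\xi)$.

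\begin{Lemma}\label{word}
For each word $A$ and polynomial $\psi$ one has $\|A(\psi v_\lm)-a(\cdot,\xi_\lm)\psi v_\lm\|\to0$.
\end{Lemma}

The factors of a word are bounded, and $a(\cdot,\xi_\lm)$ stays in a bounded subset of a finite-dimensional space of polynomials. By induction on the length it is therefore enough to treat $A=\hat X$. The expectation of $-iX_M$ in $v_\lm$ is $\la\lm,X\ra$. The variances, summed over an orthonormal basis of $\gu$, add up to $2\la\lm,\rho\ra$. Hence
\[
-iX_M(\psi v_\lm)=\la\lm,X\ra\psi v_\lm+O(|\lm|^{1/2})
\]
in $L^2(M)$. On the spaces $V_\mu$ in which $\psi v_\lm$ has components, one has $(1+\Delta)^{-1/2}=|\lm|^{-1}+O(|\lm|^{-2})$ and $X_M=O(|\lm|)$. The claim follows. \enp

\begin{Lemma}\label{top}
Let $\psi$ be a polynomial and $\kp\in\Lm^+$. Let $v$ be the component of $\psi v_\lm$ in $V_{\lm+\kp}$. Then the distance from $v$ to $E^I_{\lm+\kp}$ tends to zero.
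\end{Lemma}

We may assume that $\psi$ has a definite $\ga_I$-weight $\tau$, so that $v$ has $\ga_I$-weight $\lm+\tau$. If this is the top weight, or if $v=0$, there is nothing to prove. Otherwise
\begin{equation}\label{gap}
\la\lm,\kp-\tau\ra\geq\dep(\lm).
\end{equation}
Let $X_\beta$, for $\beta\in R_I$, be the raising operators given by root vectors of unit length. Let $\Delta_I$ be the Casimir operator of $L_I$. Then
\[
\Delta=\Delta_I+\sum_\beta[X_\beta,X_\beta^*]+2\sum_\beta X_\beta^*X_\beta.
\]
The middle sum is a derivation, and it multiplies $v_\lm$ by $2\la\lm,\rho\ra$. Also $Y_Mv_\lm=i\la\lm,Y\ra v_\lm$ for $Y$ in the Lie algebra of $L_I$. The first two terms therefore map $\psi v_\lm$ to
\[
\big(|\lm|^2+2\la\lm,\tau+\rho\ra\big)\psi v_\lm+O(1).
\]
Next, $X_\beta(\psi v_\lm)=(X_\beta\psi)v_\lm$ is bounded, and so is its component $X_\beta v$. Hence
\[
\la\Delta(\psi v_\lm),v\ra=\big(|\lm|^2+2\la\lm,\tau+\rho\ra\big)\|v\|^2+O(1).
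\]
Since $v\in V_{\lm+\kp}$, the left-hand side also equals $(|\lm|^2+2\la\lm,\kp+\rho\ra)\|v\|^2+O(1)$. So $\la\lm,\kp-\tau\ra\|v\|^2=O(1)$, and $v\to0$ by (\ref{gap}). \enp

Fix a finite set $F\subset\Lm^+$ and write $E=E(I,F)$. Let $P_\lm$ be the projection onto $\mathcal H_\lm=\bigoplus_{\kp\in F}V_{\lm+\kp}$, and let $\Pi_\lm$ be the projection onto its subspace $v_\lm E=\bigoplus_{\kp\in F}E^I_{\lm+\kp}$. The translates of this subspace are our coherent states. For $u\in\mathcal H_\lm$ and $g\in U$ define $\phi_g\in E$ by
\[
d_\lm^{1/2}\,\Pi_\lm g^{-1}u=\phi_gv_\lm.
\]

\begin{Proposition}\label{berezin}
For each word $A$, uniformly in $u\in\mathcal H_\lm$,
\[
\la Au,u\ra=\int_U\int_{M_I}a(gx,\Ad(g)\xi_\lm)\,|\phi_g(x)|^2\,dm_I(x)\,dg+o(1)\|u\|^2.
\]
\end{Proposition}

By Schur's lemma, $\int g\Pi_\lm g^{-1}dg$ acts on $V_{\lm+\kp}$ as the scalar $\dim E^I_\kp/d_{\lm+\kp}$. So (\ref{shift}) gives $d_\lm\int g\Pi_\lm g^{-1}dg=P_\lm+o(1)$ in norm. With $u_g=g^{-1}u$ we obtain
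\begin{align}
\la Au,u\ra={}&d_\lm\int_U\la A^g\Pi_\lm u_g,\Pi_\lm u_g\ra\,dg\nonumber\\
&+d_\lm\int_U\la u_g,(P_\lm-\Pi_\lm)(A^g)^*\Pi_\lm u_g\ra\,dg+o(1)\|u\|^2.\label{split}
\end{align}
The orthogonality relations and the inequality $d_\lm\leq d_{\lm+\kp}$ imply
\begin{equation}\label{schur}
d_\lm\int_U|\la u_g,y\ra|^2\,dg\leq\|u\|^2\|y\|^2\qquad(y\in\mathcal H_\lm).
\end{equation}
In the second integral of (\ref{split}), expand $\Pi_\lm u_g$ in an orthonormal basis $e_j$ of $v_\lm E$, and expand $(A^g)^*$ in finitely many fixed words $B$. By (\ref{schur}) and the Cauchy--Schwarz inequality, that term is bounded by
\[
C\|u\|^2\sum_{j,B}\|(P_\lm-\Pi_\lm)Be_j\|.
\]
Lemma \ref{conc} gives $\|\phi v_\lm\|=(1+o(1))\|\phi\|_I$, uniformly for $\phi\in E$. So each $e_j$ has the form $\phi v_\lm$ with $\phi$ bounded in $E$, and the sum tends to zero by Lemmas \ref{word} and \ref{top}.

The first term of (\ref{split}) is $\int\la A^g(\phi_gv_\lm),\phi_gv_\lm\ra\,dg$. By Lemmas \ref{word} and \ref{conc}, its integrand differs from the inner integral in the statement by $o(1)\|\phi_g\|_I^2$, uniformly in $g$. Finally, $\int\|\phi_g\|_I^2\,dg\leq C\|u\|^2$ by (\ref{schur}). \enp

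\section{Quantum limits and observability on symmetric spaces}
\begin{Definition}
A pattern is a pair $(I,F)$, where $I\subset\Sigma_0$ and $F\subset\Lm^+$ is a nonempty finite set on which $|\kp+\rho|$ is constant. A nonzero $\lm\in\Lm^+$ is adapted to $(I,F)$ if $I(\lm)=I$ and $\la\lm,\kp\ra$ is independent of $\kp\in F$. Let $\Xi(I,F)$ be the closure of the set of directions $\lm/|\lm|$ of adapted weights.

For $g\in U$, $\xi\in\Xi(I,F)$, and $\phi\in E(I,F)$ with $\|\phi\|_I=1$, the beam $\beta(g,\xi,\phi)$ is the probability measure on $S^*M$ given by
\[
a\longmapsto\int_{M_I}a(gx,\Ad(g)\xi)\,|\phi(x)|^2\,dm_I(x).
\]
\end{Definition}

For a fixed pattern the parameters $(g,\xi,\phi)$ range over a compact space, and the beam depends continuously on them. There are countably many patterns. A \emph{mixture of beams} is the integral of $\beta$ against a probability measure on the disjoint union of these parameter spaces.

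The pattern $(\emptyset,\{0\})$ yields the \emph{flat measures} $m_{g,\xi}=\beta(g,\xi,1)$, where $\xi$ is any unit vector in $\ga^+$. The measure $m_{g,\xi}$ is uniform on a \emph{lifted flat}, that is, on a maximal flat equipped with a parallel unit tangent vector field.

\begin{Theorem}\label{main}
Let $M$ be a compact connected symmetric space. Every beam is a quantum limit, and every quantum limit is a mixture of beams. The closed convex hull of the quantum limits is exactly the set of mixtures of beams.
\end{Theorem}

Let $\lm$ be adapted to $(I,F)$, and let $\phi\in E(I,F)$ have norm one. By (\ref{shift}), the function $\phi v_{k\lm}$ lies in $\bigoplus_{\kp\in F}V_{k\lm+\kp}$. Since $|k\lm+\kp+\rho|$ does not depend on $\kp$, it is an eigenfunction of $\Delta$. By Lemmas \ref{conc} and \ref{word}, the sequence $g(\phi v_{k\lm})$ has the limit $\beta(g,\xi_\lm,\phi)$ as $k\to\infty$. The set of quantum limits is closed, so it contains all beams. Hence all mixtures of beams lie in its closed convex hull.

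It remains to show that a stationary limit $\nu$ of mass one is a mixture of beams. We first divide the weights into finite clusters, as in Bourgain's argument for tori \cite{Jak}. A \emph{block} with pattern $(I,F)$ and margin $D$ is a set $\lm+F$ with the following properties. The weight $\lm$ is adapted to $(I,F)$ and has depth at least $D$. Every other element of $\Lm^+$ with the same eigenvalue is at distance at least $D$ from $\lm+F$. Two blocks with the same eigenvalue are equal or disjoint as soon as their margins exceed their diameters.

Let $(u_{n,j})_j$ be families defining $\nu$, normalized so that $\sum_j\|u_{n,j}\|^2=1$. Let $u_{n,j,\mu}$ be the component of $u_{n,j}$ in $V_\mu$, and give the weight $\mu$ the mass $\sum_j\|u_{n,j,\mu}\|^2$.

\begin{Lemma}\label{blocks}
After passing to a subsequence, there is a finite list of patterns with the following property. For every $D$ and all sufficiently large $n$, more than half of the mass lies in blocks with margin $D$ and with patterns from the list.
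\end{Lemma}

For $\mu\in\Lm^+$ put
\[
N(\mu)=\{k\in\Lm:\mu+k\in\Lm^+,\ |\mu+k+\rho|=|\mu+\rho|\},\qquad
\theta(\mu)=\big(N(\mu),(\la\mu,\alpha\ra)_{\alpha\in\Sigma_0}\big).
\]
Then $\theta(\mu)$ lies in the compact metrizable space $2^\Lm\times[0,\infty]^{\Sigma_0}$. Let $\Theta$ be the set of limits of $\theta(\mu_i)$ along sequences with $|\mu_i|\to\infty$.

Consider such a limit $\theta=(N,(t_\alpha))$. Each $k\in N$ satisfies
\begin{equation}\label{sphere}
|k|^2+2\la k,\mu_i+\rho\ra=0
\end{equation}
for large $i$. Apply this to a basis of the span of $N$ chosen inside $N$. It shows that the projection of $\mu_i+\rho$ to this span is eventually a constant vector $c$. Hence $N$ lies on the sphere $|k+c|=|c|$, and is finite. Each $t_\alpha$ lies in $|\alpha|^2\Z\cup\{\infty\}$. Therefore $\Theta$ is countable.

We attach a pattern to $\theta$. Let $I=\{\alpha:t_\alpha<\infty\}$. Choose a term $\mu^0$ of the sequence with $N\subset N(\mu^0)$ and $\la\mu^0,\alpha\ra=t_\alpha$ for $\alpha\in I$, and put $F=\mu^0+N$. Given $D$, suppose that $|\mu|$ is large enough and that $\theta(\mu)$ is close enough to $\theta$. Then $\lm=\mu-\mu^0$ lies in $\Lm^+$, satisfies $I(\lm)=I$, and has depth at least $D$. It is orthogonal to $N$, because (\ref{sphere}) holds for both $\mu$ and $\mu^0$. Moreover, $N(\mu)$ agrees with $N$ on a ball as large as we please. So $\mu$ belongs to the block $\lm+F=\mu+N$, which has margin $D$.

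Push the mass forward under $\mu\mapsto\theta(\mu)$. Along a subsequence the resulting probability measures converge, and the limit is carried by $\Theta$. Since $\Theta$ is countable, finitely many of its points carry mass greater than $\frac12$. Every open neighbourhood of these points then has mass greater than $\frac12$ for large $n$. Their patterns form the required list. \enp

Choose margins $D_n\to\infty$ so slowly that the conclusion of the lemma holds with $D=D_n$. Write each $u_{n,j}$ as the sum of its components on the distinct blocks so obtained and a remainder $u'_{n,j}$. All these pieces are eigenfunctions, and $\sum_j\|u'_{n,j}\|^2\leq\frac12$. A word has finite range, so for large $n$ it has no matrix elements between different pieces of $u_{n,j}$. Along a subsequence we therefore have $\nu=\nu_1+\nu'$. Here $\nu_1$ is the limit of the contributions of the blocks, and $\nu'$ is a stationary limit of mass at most $\frac12$.

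Apply Proposition \ref{berezin} to the component $u$ on a block $\lm+F$. Up to an error $o(1)\|u\|^2$, it expresses $\la Au,u\ra$ as the integral of $\sigma(A)$ against
\[
\int_U\beta\big(g,\xi_\lm,\phi_g/\|\phi_g\|_I\big)\,\|\phi_g\|_I^2\,dg,
\]
where the $g$ with $\phi_g=0$ are omitted. The $o(1)$ is uniform over the blocks, since the list of patterns is finite and all depths are at least $D_n$. Summation over $j$ and over the blocks produces positive measures of bounded mass on finitely many compact parameter spaces. A weak limit of these measures represents $\nu_1$ as an integral of beams.

If $\nu'\neq0$, we normalize it and repeat the argument. After $l$ steps the remainder has mass at most $2^{-l}$. Thus $\nu=\nu_1+\nu_2+\cdots$ is a mixture of beams, and Theorem \ref{main} is proved. \enp

We call the metric \emph{rational} if $\la\Lm,\Lm\ra\subset c\,\mathbb Q$ for some $c>0$. This holds when $M$ is irreducible, and also when $U$ is semisimple and the metric comes from the Killing form. Two measures are equivalent if they have the same null sets.

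\begin{Theorem}\label{classes}
Every quantum limit of a compact connected symmetric space is equivalent to a mixture of flat measures. If the metric is rational, every mixture of flat measures is a quantum limit. In that case a nonempty closed subset of $S^*M$ is the support of a quantum limit if and only if it is a union of lifted flats.
\end{Theorem}

In particular, a quantum limit gives no mass to a set whose projection to $M$ has Hausdorff dimension less than the rank. In rank at least two it cannot charge a closed geodesic.

The function $\phi$ in a beam is real analytic and not identically zero on the connected manifold $M_I$. So $|\phi|^2m_I$ is equivalent to $m_I$. The measure $m_I$ is the average of the $L_I$-translates of $m_\emptyset$, and $L_I$ fixes $\xi$. Hence $\beta(g,\xi,\phi)$ is equivalent to $\int_{L_I}m_{gl,\xi}\,dl$. Integrating over the mixture in Theorem \ref{main} proves the first assertion.

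For the second, by closedness it suffices to treat a finite convex combination $\sum t_jm_{g_j,\xi_j}$. We may assume that the $\xi_j$ lie in the open chamber and that the points $\Ad(g_j)\xi_j$ are distinct. We claim that $\Lm+\rho$ contains arbitrarily long vectors $y_j$ of equal length, with directions arbitrarily close to the $\xi_j$.

If $r=1$, this is clear: either all the $\xi_j$ agree, or $M$ is a circle. Let $r\geq2$, choose a positive integer $N$ with $N\rho\in\Lm$, and write endomorphisms of $\ga$ in a basis of $\Lm$. Consider the maps $NS/q$, where $S$ is integral and skew-adjoint, and $q\equiv1\pmod N$ is a positive integer. Since the metric is rational, they are dense among the skew-adjoint maps. Hence their Cayley transforms $R=(q-NS)^{-1}(q+NS)$ are dense in $SO(\ga)$. The positive integer $d=\det(q-NS)$ and the integral matrix $dR$ are both congruent to $1$ modulo $N$, so both preserve $\Lm+\rho$. Choose such $R_j$, with associated integers $d_j$, so that $R_j\xi_1$ is close to $\xi_j$. Choose a long vector $y\in\Lm+\rho$ with direction close to $\xi_1$. The vectors $y_j=(\prod_id_i)R_jy$ prove the claim.

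We thus obtain weights $\mu_{n,j}\in\Lm^+$ that tend to infinity in the directions $\xi_j$, and whose eigenvalue depends only on $n$. By Lemmas \ref{conc} and \ref{word} with $I=\emptyset$, the sequence $g_jv_{\mu_{n,j}}$ has the limit $m_{g_j,\xi_j}$. These measures have disjoint supports. So the eigenfunctions $\sum_jt_j^{1/2}g_jv_{\mu_{n,j}}$ have the required limit.

Lastly, the support of a mixture of flat measures is the union of the lifted flats indexed by the support of the mixing measure. Conversely, let $Z$ be a nonempty closed union of lifted flats. The pairs $(g,\xi)$ whose lifted flat lies in $Z$ form a compact set, and a mixing measure with this support gives a quantum limit with support $Z$. \enp

We turn to the Schr\"odinger equation. No rationality is assumed.

\begin{Theorem}\label{obs}
Let $M$ be a compact connected symmetric space and $b\in C(M)$. The following are equivalent.
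\begin{enumerate}
\item The function $b$ does not vanish identically on any maximal flat.
\item There is a $C$ such that $\|u\|\leq C\|bu\|$ for all eigenfunctions $u$ of $\Delta$.
\item The function $b$ observes the Schr\"odinger equation in some time $T>0$.
\item The function $b$ observes the Schr\"odinger equation in every time $T>0$.
\end{enumerate}
\end{Theorem}

Clearly 4 implies 3, and 3 implies 2. Condition 2 implies 1, because flat measures are quantum limits.

Assume 1. Each manifold $gM_I$ contains a maximal flat, so $b$ is nonzero on a nonempty open subset of it. By analyticity of $\phi$, the function $|b|^2$ has positive integral against every beam. By Theorem \ref{main} the same holds for every quantum limit. Hence there is no sequence of normalized eigenfunctions with $\|bu_n\|\to0$ and unbounded eigenvalues. There is none with bounded eigenvalues either, since the eigenspaces are finite-dimensional and consist of analytic functions. Thus 1 implies 2.

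To prove that 1 implies 4, define an operator $\mathcal W(H)$, for $H\in\ga$, by
\[
\mathcal W(H)|_{V_\lm}=\sum_{w\in W}e^{i\la w(\lm+\rho),H\ra}.
\]
Its norm is at most $|W|$. We use the local Paley--Wiener theorem of \'Olafsson and Schlichtkrull \cite{OS}, in the following form. Suppose that $U$ is semisimple and that $\ep$ is sufficiently small. Let $h$ be a smooth $W$-invariant function on $\ga$, supported in $|H|\leq\ep$. Then the operator that acts on $V_\lm$ by $\int h(H)e^{i\la\lm+\rho,H\ra}dH$ has its kernel supported within distance $\ep$ of the diagonal.

Letting $h$ tend to $\sum_w\delta_{wH}$, we see that $\mathcal W(H)$ enlarges supports by at most $\ep$ when $|H|<\ep$. A general $M$ is finitely covered by the product of a flat torus and a space with semisimple $U$. On this cover, $\mathcal W(H)$ is the tensor product of a translation and the operator just discussed, and it commutes with pull-back from $M$. In all cases, then, $\mathcal W(H)$ enlarges supports by at most $2\ep$ when $|H|<\ep$.

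By compactness of $U$ there is an $s>0$ such that the maximum of $|b|$ on each maximal flat exceeds $2s$. The function $b_1=\max(|b|-2s,0)$ satisfies 1, and hence 2. Given $T$, choose $\ep<T/2$ so small that $|b|\geq s$ within distance $2\ep$ of the support of $b_1$. For $|H|<\ep$, the function $b_1\mathcal W(H)f$ depends only on the restriction of $f$ to $\{|b|\geq s\}$. Therefore
\begin{equation}\label{local}
\|b_1\mathcal W(H)f\|\leq|W|\,\|b_1\|_\infty\,s^{-1}\|bf\|\qquad(f\in L^2(M)).
\end{equation}

Let $u=\sum u_\lm$ be a polynomial, with $u_\lm\in V_\lm$. Then
\[
b_1\mathcal W(H)e^{-it(\Delta+|\rho|^2)}u=\sum_{\lm\in\Lm^+}\sum_{w\in W}e^{i(\la w(\lm+\rho),H\ra-t|w(\lm+\rho)|^2)}\,b_1u_\lm.
\]
The vectors $w(\lm+\rho)$ are pairwise distinct, since $\lm+\rho$ lies in the open chamber. They belong to the lattice $N^{-1}\Lm$, where $N\rho\in\Lm$. Apply Lemma \ref{torus} with coefficients in $L^2(M)$, with $c=0$, and with time translated by $T/2$. Together with condition 2 for $b_1$ and (\ref{local}), it gives
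\begin{align*}
\|u\|^2\leq C\sum_\lm\|b_1u_\lm\|^2&\leq C'\int_0^T\!\!\int_{|H|<\ep}\|b_1\mathcal W(H)e^{-it\Delta}u\|^2\,dH\,dt\\
&\leq C''\int_0^T\|b\,e^{-it\Delta}u\|^2\,dt.
\end{align*}
Polynomials are dense in $L^2(M)$, so 4 follows. \enp

We close with an example. The maximal flats of $S^2\times S^2$ are the products of two great circles, and any two great circles meet. By Theorem \ref{obs}, two free quantum particles on a sphere can be observed from an arbitrarily thin neighbourhood of the diagonal, in an arbitrarily short time, although there are geodesics that never enter this neighbourhood.

\end{document}
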